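\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\jb}[1]{\langle#1\rangle}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Ai}{\operatorname{Ai}}

\begin{document}
\title{Dispersive Stability of the Fermi-Pasta-Ulam-Tsingou Lattice on $\Z^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Small localized solutions of the Fermi-Pasta-Ulam-Tsingou lattice on $\Z^d$,
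$d\ge2$, scatter to linear waves for every smooth interaction potential with a
nondegenerate minimum. Quadratic forces are allowed, and no null condition is
needed. On $\Z$, all small data in $\jb{x}^{-1}\ell^2$ disperse if and only if the
potential has no cubic term. In that case, which includes the $\beta$-chain, we
determine the long-time asymptotics. Solutions decay at the linear rate, acquire a
logarithmic phase correction inside the light cone, and converge to Painlev\'e II
profiles along its boundary.
\end{abstract}

\maketitle

\section{Introduction}

The equation $u_{tt}=\sum_j\partial_jV_j'(\partial_ju)$ on $\R^d$ is the simplest
model of an anharmonic elastic medium. Its linear waves decay like
$|t|^{-(d-1)/2}$. For $d\le3$ this rate is not integrable, and a quadratic term in
the forces $V_j'$ typically makes small smooth solutions break down in finite time
(cf. \cite{John}, \cite{Alinhac}).

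Our subject is the same medium before the continuum limit is taken, namely the
Fermi-Pasta-Ulam-Tsingou (FPUT) lattice
\begin{equation}\label{eq:FPUT}
u_{tt}(x,t)=\sum_{j=1}^d\Big(V_j'\big(u(x+e_j,t)-u(x,t)\big)
-V_j'\big(u(x,t)-u(x-e_j,t)\big)\Big),\qquad x\in\Z^d.
\end{equation}
Here $u$ is real, and the potentials are smooth with $V_j(0)=V_j'(0)=0$ and
$V_j''(0)=\la_j>0$. Write $\nabla_ju(x)=u(x+e_j)-u(x)$. Conservation of the energy
\begin{equation}\label{eq:energy}
E=\sum_{x\in\Z^d}\Big(\frac12u_t^2+\sum_{j=1}^dV_j(\nabla_ju)\Big)
\end{equation}
shows that if $(\nabla u,u_t)$ is initially small in $\ell^2$, then the solution is
global and stays small. It does not say what becomes of the solution. The problem
of dispersive stability is to decide whether a small localized disturbance spreads
out and dies away, as it does in a harmonic lattice.

The harmonic lattice is by now well understood. Its dispersion relation is
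\begin{equation}\label{eq:gamma}
\gamma(k)=\Big(\omega^2+\sum_{j=1}^d2\la_j(1-\cos k_j)\Big)^{1/2},
\end{equation}
with $\omega=0$ for \eqref{eq:FPUT} and $\omega>0$ for the discrete Klein-Gordon
equation. On $\Z$ the fundamental solution has size $|t|^{-1/2}$ inside the light
cone and $|t|^{-1/3}$ on its boundary. In higher dimensions caustics appear inside
the cone. They were found by Schultz~\cite{Schultz} for $\omega=0$, and Borovyk and
Goldberg~\cite{BG} showed that on $\Z^2$ they produce the rate $|t|^{-3/4}$ for all
$\omega,\la_1,\la_2>0$. Sharp rates for isotropic lattices of higher dimension are
obtained in \cite{Schultz}, \cite{CI}, \cite{BCH} and, for all $d\ge5$, in
\cite{YZ}.

These bounds give dispersive stability when the nonlinear force vanishes to high
enough order. The first such results for Klein-Gordon chains are due to Stefanov
and Kevrekidis~\cite{SK}. Mielke and Patz~\cite{MP} treated FPUT and Klein-Gordon
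chains, and their general theorem asks for a degree greater than $4$. For the
Klein-Gordon equation on $\Z^2$, degrees above $10/3$ are covered in \cite{BG}, and
degrees above $(7+\sqrt{97})/6\approx2.81$ by Cuenin and Ikromov~\cite{CI}. The
force of a generic potential, however, has a term of degree $2$, and the $\alpha$-
and $\beta$-chains of \cite{FPU} have degrees $2$ and $3$. For these models there
are long-wave approximations on finite time intervals (see \cite{SW}) and a theory
of solitary waves (see \cite{FP}). To our knowledge, the behavior of the radiation
as $t\to\infty$ has been determined only in the integrable case of the Toda chain
(see \cite{KT}).

We settle the question of dispersive stability for \eqref{eq:FPUT} in every
dimension and for every potential. When $d\ge2$ the lattice is always stable, and
small solutions behave linearly at infinity. When $d=1$ it is stable exactly when
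$V'''(0)=0$. A cubic force then leaves the decay rate unchanged but alters the
asymptotics at leading order, so it cannot be treated as a perturbation.

Technical notes: For $d\ge2$ we use the $\ell^{4/3}\to\ell^4$ scheme of
Strauss~\cite{Strauss}, in which the rate $|t|^{-3/4}$ is enough for cubic terms.
Quadratic terms are nonresonant, but only barely so at low frequencies, where the
normal form of Shatah~\cite{Shatah} is singular. We treat them by a splitting in
temporal frequency, as Bourgain~\cite{Bourgain} and Hadac, Herr and Koch~\cite{HHK}
did for the KP-II equation. Because of the caustics the two ideas do not suffice as
they stand. The missing decay is supplied by a partial normal form in
Lemma~\ref{lm:slow}.

For $d=1$ the model is the modified Korteweg-de Vries equation. Its asymptotics
were found by Deift and Zhou~\cite{DZ} using integrability, and without it in
\cite{HN}, \cite{GPR} and \cite{HG}. We use the norms of the last three papers.
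Their energy estimates rest on a dilation symmetry, which the lattice does not
have. Stewart~\cite{Stewart} overcame a similar difficulty for the Ablowitz-Ladik
equation. From Ifrim and Tataru~\cite{IT} we take the method of testing by wave
packets and the idea of correcting the weight operator by a nonlinear term. The new
ingredient is Proposition~\ref{prop:division}. It shows that the correction exists
and has a smooth symbol, in spite of the inflection points of the dispersion
relation and the nontrivial (umklapp) resonances of the chain.

The results are stated in Section~\ref{sec:results}. They are proved in
Section~\ref{sec:proofs}, granting four propositions about the dispersion relation.
Those propositions are established in Section~\ref{sec:phase}.

\section{Main results}\label{sec:results}

We write $\norm{\cdot}_p$ for the norm of $\ell^p(\Z^d)$ and
$\jb{x}=(1+|x|^2)^{1/2}$. Constants depend only on $d$ and the potentials. Since
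\eqref{eq:FPUT} is reversible, we consider positive times only.

\begin{thm}\label{thm:high}
Let $d\ge2$. There exist $\eps_*,\delta,C>0$ with the following property. If
$\eps_0=\norm{(\nabla u,u_t)(0)}_{8/7}\le\eps_*$, then the solution of
\eqref{eq:FPUT} satisfies
\begin{equation}\label{eq:l4}
\norm{(\nabla u,u_t)(t)}_4\le C\eps_0\jb{t}^{-3/8}.
\end{equation}
Moreover there is a finite-energy solution $u^+$ of the linearized equation with
\begin{equation}\label{eq:scatter}
\norm{(\nabla u,u_t)(t)-(\nabla u^+,u^+_t)(t)}_2\le C\eps_0^2\jb{t}^{-\delta}.
\end{equation}
\end{thm}

Now let $d=1$. Rescale time so that $V''(0)=1$, and interleave the velocities and
strains in a single sequence,
\[
w(2n,t)=u_t(n,t),\qquad w(2n+1,t)=u(n+1,t)-u(n,t).
\]
The light cone for $w$ is $|x|\le2t$. Distance from its boundary is measured by
\[
\rho(x,t)=t^{-1/3}+\min\big(1,\,|1-x^2/4t^2|^{1/2}\big).
\]

\begin{thm}\label{thm:chain}
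Let $d=1$ and $V(r)=\frac12r^2+\frac\beta4r^4+O(r^5)$ with $\beta\in\R$. There exist
$\eps_*,C>0$ such that if $\eps_0=\norm{\jb{x}w(0)}_2\le\eps_*$, then
\begin{equation}\label{eq:decay}
|w(x,t)|\le C\eps_0\big(t\rho(x,t)\big)^{-1/2}\le C\eps_0t^{-1/3}
\qquad\text{for all }x\in\Z,\ t\ge1.
\end{equation}
Moreover there is a continuous function $W$ on $(0,\pi)$, with $|W|\le C\eps_0$ and
$\int_0^\pi|W|^2\,dk=2\pi E$, such that for $x=-2t\cos k$ and $t\sin^3k\ge1$,
\begin{equation}\label{eq:modified}
(\pi t\sin k)^{1/2}w(x,t)=
\re\Big(W(k)\,e^{i(kx+2t\sin k-\frac\pi4+\frac{3\beta}{4\pi}|W(k)|^2\log t)}\Big)
+O\big(\eps_0(t\sin^3k)^{-1/12}\big).
\end{equation}
\end{thm}

The boundary of the light cone is described by the Painlev\'e II equation
\begin{equation}\label{eq:PII}
Q''=yQ-3\beta Q^3.
\end{equation}
We recall some facts about it (see \cite{HM} and \cite{BBDI}). A real solution that
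tends to zero as $y\to+\infty$ is asymptotic there to $c\Ai(y)$, and the constant
$c$ determines it. For small $c$ the solution is global and is
$O(\jb{y}^{-1/4})$. Its improper integral over $\R$ equals $\nu^{-1}\arctan(\nu c)$,
where $\nu^2=3\beta/2$; this is read as $c$ if $\beta=0$. For small $m$, let $Q_m$ be
the solution with $c=\nu^{-1}\tan(\nu m)$, whose integral is $m$.

\begin{thm}\label{thm:front}
In the setting of Theorem~\ref{thm:chain}, define the conserved quantities
$m_\pm=\sum_{n}(\nabla u\mp u_t)$ and put $y=(|x|-2t)t^{-1/3}$. Then as
$t\to\infty$,
\[
\sup_{x\le0}\big|t^{1/3}w(x,t)-Q_{m_-}(y)\big|
+\sup_{x\ge0}\big|t^{1/3}(-1)^{x+1}w(x,t)-Q_{m_+}(y)\big|\longrightarrow0.
\]
\end{thm}

In particular the rate $t^{-1/3}$ is attained unless $m_+=m_-=0$. Call the lattice
\emph{dispersively stable} if $\norm{(\nabla u,u_t)(t)}_\infty\to0$ whenever
$\norm{\jb{x}^d(\nabla u,u_t)(0)}_2$ is sufficiently small.

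\begin{cor}\label{cor:class}
The lattice \eqref{eq:FPUT} is dispersively stable if and only if $d\ge2$, or $d=1$
and $V'''(0)=0$.
\end{cor}

\begin{rem}
The instability in Corollary~\ref{cor:class} is caused by the solitary waves of
Friesecke and Pego~\cite{FP}, which are small in the weighted norm just used. We do
not describe the other small solutions of a chain with $V'''(0)\ne0$. Nor do we
claim that the exponent in \eqref{eq:l4} is optimal.
\end{rem}

\subsection{Remarks on the pinned lattice ($\omega>0$)}
For $d\ge2$ one may add to \eqref{eq:FPUT} any smooth on-site force
$-\omega^2u+O(u^2)$ with $\omega>0$. Theorem~\ref{thm:high} then holds with
$(u,u_t)$ in place of $(\nabla u,u_t)$. This case is much easier, because $\gamma$
is smooth and $\gamma(k_1)+\gamma(k_2)-\gamma(k_1+k_2)$ is bounded away from zero.
The proof below applies with $P_1$ equal to the identity and no other frequency
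blocks.

\section{Proof of the main results}\label{sec:proofs}

The Fourier transform is $\hat g(k)=\sum_xg(x)e^{-ik\cdot x}$ for
$k\in\T^d=(\R/2\pi\Z)^d$. We write $A\lesssim B$ for $A\le CB$, and $A\sim B$ if also
$B\lesssim A$. Both decay estimates are proved by a continuity argument, with a
small parameter $\eps\ge\eps_0$ that is eventually taken to be a large multiple of
$\eps_0$.

\subsection{Proof of Theorem \ref{thm:high}}
Put $r_j=\nabla_ju$ and $n_j(r)=V_j'(r)-\la_jr=\alpha_jr^2+O(r^3)$. Regard $\gamma$
as a Fourier multiplier and let $z=\gamma u+iu_t$, where $\gamma u$ means
$\gamma^{-1}\sum_j\la_j\nabla_j^*r_j$. Then $r_j=\nabla_j\gamma^{-1}\re z$ and
$\norm{z}_2\sim\norm{(\nabla u,u_t)}_2\lesssim\eps_0$. The profile $f=e^{it\gamma}z$
satisfies
\begin{equation}\label{eq:profile}
\partial_tf=e^{it\gamma}F,\qquad F=-i\sum_j\nabla_j^*n_j(r_j).
\end{equation}

Fix a small $c_0>0$ and a Littlewood-Paley decomposition $1=\sum_NP_N$, with
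$N=1,\frac12,\frac14,\dots$. The symbol of $P_N$ is supported in the block
$c_0N/2\le|k|\le2c_0N$ if $N<1$, and in the block $|k|\ge c_0/2$ if $N=1$. On
functions with frequencies in block $N$, the operators $\nabla_j\gamma^{-1}$ and
$N^{-1}\nabla_j$ are bounded on every $\ell^p$, uniformly in $N$. Since $d\ge2$, such
functions also obey Bernstein's inequality in the form
$\norm{g}_q\lesssim N^{2/p-2/q}\norm{g}_p$ for $p\le q$.

Two facts about $\gamma$ are needed. Define
\[
\Theta_N(t)=\min\big(N^{3/4}|t|^{-1/4},\,|t|^{-1/2}\big)\quad\text{for }N<1,
\qquad\Theta_1(t)=|t|^{-3/8}.
\]

\begin{prop}\label{prop:disp}
If $\hat g$ is supported in block $N$, then
$\norm{e^{-it\gamma}g}_4\lesssim\Theta_N(t)\norm{g}_{4/3}$.
\end{prop}

\begin{prop}\label{prop:three}
If $k_1+k_2+k_3=0$ in $\T^d$, then for every choice of signs
\[
|\gamma(k_1)\pm\gamma(k_2)\pm\gamma(k_3)|\gtrsim
\min_i\gamma(k_i)\,\max_i\gamma(k_i)^2.
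\]
\end{prop}

Let $a_N=N^{1/4}\Theta_N$. Assume that for all $N$, all $s\in[1,s_*]$ and all
$t\in[s/8,8s]$,
\begin{equation}\label{eq:boot}
\norm{e^{-it\gamma}P_Nf(s)}_4\le\eps a_N(s),\qquad
\norm{P_Nf(s)}_2\le\eps N^{3/4}.
\end{equation}
We will prove the same bounds with $C(\eps_0+\eps^2)$ in place of $\eps$. Note that
for $t\ge1$,
\begin{equation}\label{eq:aN}
a_N(t)\le\min\big(Nt^{-1/4},\,N^{5/8}t^{-3/8}\big),\qquad
\sum_{N<1}a_N(t)\lesssim t^{-1/2}.
\end{equation}
In particular $\norm{z(t)}_4+\norm{r_j(t)}_4\lesssim\eps t^{-3/8}$.

The first step is to measure how slowly the profile moves.

\begin{lem}\label{lm:slow}
Let $T\ge2$ and $t,t'\in[T/2,2T]\cap[1,s_*]$. Then
\[
\norm{P_N(f(t)-f(t'))}_2\lesssim\eps^2\big(G_N|t-t'|+T^{-3/4}\big),\qquad
G_N=N^{3/2}T^{-7/8}+N^{1/2}T^{-9/8}.
\]
\end{lem}

\begin{proof}
Fix $j$ and drop it from the notation. By Bernstein's inequality, the terms of order
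three and higher contribute at most $CN^{3/2}\norm{r}_4^3\lesssim\eps^2G_N$ to
$\norm{P_NF}_2$. Let $r^\flat=\sum_{N'\le1/16}P_{N'}r$ and $r^\sharp=r-r^\flat$, so
that
\[
r^2=(r^\sharp)^2+2r^\flat P_1r+r^\flat\big(2(1-P_1)r-r^\flat\big).
\]
The second term is $O(\eps^2T^{-7/8})$ in $\ell^2$, and it contributes only when
$N\sim1$. The third is $O(\eps^2T^{-1})$ by \eqref{eq:aN}, and $NT^{-1}\le G_N$.

The contribution of $(r^\sharp)^2$ to the Fourier transform of $P_N\partial_tf$ is a
sum of terms
\[
\int e^{it\Phi}b(k,k_1)\hat f_1(k_1)\hat f_2(k-k_1)\,dk_1,\qquad
\Phi=\gamma(k)\pm\gamma(k_1)\pm\gamma(k-k_1),
\]
where each $f_i$ is $f$ or $\bar f$. The symbol $b$ is supported where $|k|\sim N$
and $|k_1|\sim|k-k_1|\sim1$. Its derivatives of order $l$ in $k$ and of any order in
$k_1$ are $O(N^{1-l})$. If the two signs in $\Phi$ are opposite, then $\Phi$ obeys
the same bounds, and $|\Phi|\gtrsim N$ by Proposition~\ref{prop:three}. If they
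agree, then $|\Phi|\gtrsim1$. In both cases the derivatives of $b/\Phi$ are
$O(N^{-l})$. The bilinear operator $B$ with symbol $b/(i\Phi)$ therefore has a kernel
bounded in $\ell^1$, and it satisfies H\"older's inequality uniformly in $N$.

Integrate by parts in time. The boundary terms are bounded in $\ell^2$ by
$C\norm{z}_4^2\lesssim\eps^2T^{-3/4}$. Up to conjugates, the new integrands are
$e^{it\gamma}B(F,z)$ and $e^{it\gamma}B(z,F)$. Their $\ell^2$ norms are at most
$CN^{1/2}\norm{F}_2\norm{z}_4\lesssim\eps^3N^{1/2}T^{-9/8}$.
\end{proof}

We estimate the Duhamel integral by testing it against a free wave
$\psi(t)=e^{-it\gamma}P_Kg$, where $K$ is dyadic and $g\in\ell^2$. With
$\delta=1/100$, set
\[
\norm{\psi}_*=\int_\R\jb{t}^{-1-\delta}\norm{\psi(t)}_4\,dt,\qquad
b_K(T)=\min\big(K^{1/2}T^{-1/4},\,K^{-1/4}T^{-1/2},\,K^{3/4}\big).
\]
Choose $\chi_0\in C_c^\infty((\frac12,2))$ such that the functions $\chi_0(t/T)$,
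$T\in2^\Z$, sum to one for $t>0$.

\begin{lem}\label{lm:main}
Let $s\in[1,s_*]$, $2\le T\le2s$ and $\zeta(t)=\chi_0(t/T)1_{t\le s}$. Then
\[
\Big|\int\zeta(t)\jb{F(t),\psi(t)}\,dt\Big|\lesssim
\eps^2T^{-\delta}\big(K^{1/4}\norm{\psi}_*+b_K(T)\norm{P_Kg}_2\big),
\]
and the last term may be omitted if $s\ge2T$.
\end{lem}

\begin{proof}
Let $I=[T/2,\min(2T,s)]$. Say that a part of $\jb{F,\psi}$ has \emph{size} $S$ if it
is bounded on $I$ by $C\eps^2S\norm{\psi(t)}_4$. A total size of
$K^{1/4}T^{-1-2\delta}$ is acceptable. The terms of order three and higher have size
$KT^{-9/8}$.

The quadratic part is a sum of terms
$\sum_xz_1z_2\overline{\nabla_j\psi}$, where $z_i$ is
$\nabla_j\gamma^{-1}e^{-it\gamma}P_{N_i}f(t)$ or its conjugate. Let $N$ and $M$ be the
smallest and largest of $K,N_1,N_2$. The middle one is comparable to $M$, or else
the term vanishes. So either $K\sim M$ and one of the $N_i$ equals $N$, or $K=N$ and
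$N_1\sim N_2\sim M$. Put $\eta=1/24$.

\emph{Case 1: $NM^2\le T^{-1+\eta}$.} Place a factor of frequency $\sim M$ in
$\ell^2$ and the other one in $\ell^4$, and use \eqref{eq:aN} and $N\le M$. The sizes
in the two configurations are
\begin{align*}
M\cdot M^{3/4}\cdot NT^{-1/4}&\lesssim K^{1/4}(NM^2)^{5/6}T^{-1/4}&&(K\sim M),\\
N\cdot M^{3/4}\cdot M^{5/8}T^{-3/8}&\le K^{1/4}(NM^2)^{17/24}T^{-3/8}&&(K=N).
\end{align*}
For fixed $K$ these sum geometrically to $O(K^{1/4}T^{-13/12+\eta})$.

\emph{Case 2: $NM^2>T^{-1+\eta}$.} Now $M\ge T^{-1/3}$ and $N\ge T^{-1}$, so there
are $O(\log T)$ terms for each $K$. Also $G_M\lesssim M^{5/4}T^{-7/8}$. Choose
$\mu\sim NM^2$ so that the phases in Proposition~\ref{prop:three} have modulus at
least $4\mu$ on the three blocks. Let $\varphi_\mu(t)=\mu\varphi(\mu t)$, where
$\hat\varphi$ is smooth, real and even, supported in $[-1,1]$, and equal to one near
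zero. Extend $f$ from $I$ to a continuous function on $\R$ that is constant on
each side of $I$, and write
\[
f=f^<+f^>,\qquad f^<=\varphi_\mu*f.
\]
Split $z_i=z_i^<+z_i^>$ accordingly. Averaging \eqref{eq:boot} shows that
$\norm{z_i^<}_2\lesssim\eps N_i^{3/4}$ for all $t$, and that
$\norm{z_i^<}_4\lesssim\eps a_{N_i}(T)$ for $t\in[T/4,4T]$. Lemma~\ref{lm:slow} gives
\begin{equation}\label{eq:fast}
\norm{z_i^>}_2\lesssim\eps^2\big(\mu^{-1}G_{N_i}+T^{-3/4}\big).
\end{equation}

Consider $z_1z_2-z_1^<z_2^<=z_1^>z_2+z_1^<z_2^>$, and place the factor $z_i^>$ in
$\ell^2$. The last term of \eqref{eq:fast} produces size $KT^{-9/8}$. For the first
term there are three possibilities. If $K\sim M$, $N_i\sim M$ and the other factor
has frequency $N$, the size is
\[
M\cdot\frac{M^{5/4}T^{-7/8}}{NM^2}\cdot NT^{-1/4}=M^{1/4}T^{-9/8}.
\]
If $K\sim M$ and $N_i=N$, it is
\[
M\cdot\frac{G_N}{NM^2}\cdot M^{5/8}T^{-3/8}
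\le M^{1/8}T^{-5/4}+M^{5/8}(NM^2)^{-1/2}T^{-3/2}\lesssim M^{1/4}T^{-1-\eta/2}.
\]
If $K=N$, use $\norm{\psi}_8\lesssim K^{1/4}\norm{\psi}_4$ and place the remaining
factor in $\ell^{8/3}$, where by interpolation it is $O(\eps M^{11/16}T^{-3/16})$.
The size is
\[
N\cdot\frac{M^{5/4}T^{-7/8}}{NM^2}\cdot M^{11/16}T^{-3/16}\cdot K^{1/4}
=K^{1/4}M^{-1/16}T^{-17/16}\le K^{1/4}T^{-25/24}.
\]
All of these remain acceptable after multiplication by $\log T$.

We are left with $H(t)=\sum_xz_1^<z_2^<\overline{\nabla_j\psi}$. This is a bounded
function on $\R$ whose spectrum does not meet $(-2\mu,2\mu)$. Hence
$\int\zeta H=\int(\zeta-\varphi_\mu*\zeta)H$. The function $\zeta$ is smooth on the
scale $T$ except for a jump at $s$, and $\mu T\gtrsim T^\eta$. Therefore
\[
|\zeta-\varphi_\mu*\zeta|(t)\lesssim
T^{-1}\jb{t}^{-2}+\jb{\mu(t-s)}^{-2}1_{|t-s|\le T/4},
\]
where the second term is absent if $s\ge2T$. The first term is harmless, because
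$|H(t)|\lesssim\eps^2K\norm{\psi(t)}_4$ for all $t$. For the second, place both
$z_i^<$ in $\ell^4$. It contributes at most $C\eps^2\norm{P_Kg}_2$ times
\[
\frac K\mu a_{N_1}(T)a_{N_2}(T)\lesssim
\begin{cases}M^{-3/8}T^{-5/8}&(K\sim M),\\ M^{-3/4}T^{-3/4}&(K=N).\end{cases}
\]
Since $K\ge T^{-1}$, the third entry in the definition of $b_K$ can be ignored. In
the first configuration $b_K\sim M^{-1/4}T^{-1/2}$, and the ratio of our bound to
$b_K$ is $O(T^{-1/12})$. In the second, its ratios to the first two entries of $b_K$
are at most $(NM^2T)^{-1/2}\le T^{-\eta/2}$ and $M^{-1/2}T^{-1/4}\le T^{-1/12}$. This
proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:high}]
For $0\le t\le2$ the energy bound gives
$|\jb{F,\psi}|\lesssim\eps_0^2K\norm{\psi(t)}_4$. Adding the estimates of
Lemma~\ref{lm:main} over dyadic $T$, we find that
\begin{equation}\label{eq:dual}
|\jb{P_K(f(s)-f(0)),g}|\lesssim
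\eps^2\big(K^{1/4}\norm{\psi}_*+b_K(s)\norm{P_Kg}_2\big).
\end{equation}
If $\norm{g}_2=1$, then $\norm{\psi}_*\lesssim K^{1/2}$, and the right side is
$O(\eps^2K^{3/4})$. Next let $g=e^{it\gamma}g_0$, with $\norm{g_0}_{4/3}=1$ and
$t\in[s/8,8s]$. Then $\norm{P_Kg}_2\lesssim K^{1/2}$, and by
Proposition~\ref{prop:disp}
\[
\norm{\psi}_*\lesssim\int\jb{t'}^{-1-\delta}\Theta_K(t-t')\,dt'\lesssim\Theta_K(s).
\]
So the right side of \eqref{eq:dual} is $O(\eps^2a_K(s))$. Finally, Bernstein's
inequality gives $\norm{P_Kf(0)}_{4/3}\lesssim\eps_0K^{1/4}$ and
$\norm{P_Kf(0)}_2\lesssim\eps_0K^{3/4}$. Thus \eqref{eq:boot} holds with
$C(\eps_0+\eps^2)$ in place of $\eps$, and for $s=1$ no hypothesis was used.

The best constant in \eqref{eq:boot} is continuous in $s_*$, because
$\norm{P_N\partial_tf}_2\lesssim\eps_0^2N^2$. Hence \eqref{eq:boot} holds for all $s$
with $\eps\sim\eps_0$, which gives \eqref{eq:l4}. For $s'>s\ge2$, only the scales
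$T\ge s/2$ contribute to $f(s')-f(s)$. Therefore
$\norm{P_K(f(s')-f(s))}_2\lesssim\eps_0^2K^{3/4}s^{-\delta}$, and summation in $K$
gives \eqref{eq:scatter}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:chain}}
Define $Dw(x)=w(x+1)-w(x-1)$ and $Aw(x)=w(x+1)+w(x-1)$, with symbols $2i\sin k$ and
$2\cos k$. Let $\chi(x)=\frac12(1-(-1)^x)$ be the indicator of the odd integers, and
let $n(r)=V'(r)-r$. Then \eqref{eq:FPUT} becomes
\begin{equation}\label{eq:w}
(\partial_t-D)w=D\big(\chi\,n(w)\big).
\end{equation}
This equation is invariant under the reflection $w(x)\mapsto(-1)^{x+1}w(-x)$.

The profile is now $f=e^{-tD}w$. The operator $L=x+tA=e^{tD}xe^{-tD}$ commutes with
$\partial_t-D$, and $\norm{Lw}_2\sim\norm{\partial_k\hat f}_{L^2}$. The solution is
$C^1$ in time with values in $\jb{x}^{-1}\ell^2$, where it has norm $O(\eps_0)$ for
$t\le1$. Our hypothesis is that
\begin{equation}\label{eq:boot1}
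\norm{\hat f(t)}_{L^\infty}+t^{-1/6}\norm{Lw(t)}_2\le\eps
\qquad\text{for }1\le t\le t_*.
\end{equation}

\begin{prop}\label{prop:linear}
If \eqref{eq:boot1} holds at time $t$, then $|w|\lesssim\eps(t\rho)^{-1/2}$ and
$|Dw|\lesssim\eps(\rho/t)^{1/2}$. For $x\le0$ the last bound also holds for
$w(x+1)-w(x)$. If $x=-2t\cos\kappa$ with $0<\kappa<\pi$, and
$\theta=\kappa x+2t\sin\kappa$, then
\[
(\pi t\sin\kappa)^{1/2}w(x,t)=\re\big(\hat f(\kappa,t)e^{i\theta-i\pi/4}\big)
+O\big(\eps(t\sin^3\kappa)^{-1/12}\big).
\]
\end{prop}

Write $w^y=w(\cdot+y)$. We will use the consequences
\begin{gather}
\norm{w}_\infty\lesssim\eps t^{-1/3},\qquad
\norm{w}_6^3\lesssim\eps^3t^{-5/6},\label{eq:prod1}\\
\norm{w^yDw}_\infty+\norm{w^yAw-wAw^y}_\infty\lesssim\jb{y}\eps^2t^{-1}.
\label{eq:prod2}
\end{gather}
The $\ell^6$ bound follows by summing $(t\rho)^{-3}$ over $|x|\le3t$, and by using
$|w|\lesssim\eps t^{-1/2}$ and $\norm{w}_2\lesssim\eps$ elsewhere. For
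\eqref{eq:prod2}, use $\rho(x,t)\lesssim\jb{y}\rho(x+y,t)$ and the identity
$t(w^yAw-wAw^y)=w^yLw-w(Lw)^y+yww^y$.

Let $q\ge3$ and $\sigma\in\{0,\pi\}$. To a smooth symbol
$b(k)=\sum_yb_ye^{ik\cdot y}$ on $\T^q$ we associate the operator
\[
\cM_b(w_1,\dots,w_q)(x)=e^{i\sigma x}\sum_{y\in\Z^q}b_y\prod_{j=1}^qw_j(x+y_j).
\]
Its output frequency and its phase are
\[
k_*=k_1+\dots+k_q+\sigma,\qquad\Phi=2\sum_{j=1}^q\sin k_j-2\sin k_*.
\]
The dependence on $q$ and $\sigma$ is suppressed. The case $\sigma=\pi$ comes from
the factor $\chi$ and accounts for umklapp interactions. The following statement
is our substitute for dilation symmetry.

\begin{prop}\label{prop:division}
There are smooth real functions $X_1,\dots,X_q$ and $a$ on $\T^q$, with $X_j$ odd and
$a$ even under $k\mapsto-k$, such that
\[
\sum_jX_j=2\sin k_*,\qquad\sum_jX_j\partial_j\Phi=a\Phi.
\]
\end{prop}

\begin{lem}\label{lm:weight}
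Under \eqref{eq:boot1} one has $\norm{Lw(t)}_2\lesssim(\eps_0+\eps^2)t^{1/6}$.
\end{lem}

\begin{proof}
By Taylor's formula, the right side of \eqref{eq:w} is
\[
\sum_{q=3,4}\ \sum_{\sigma=0,\pi}c_{q,\sigma}\cM_{2i\sin k_*}(w,\dots,w)
+D(\chi\,\tilde n(w)),
\]
with real constants $c_{q,\sigma}$ and $\tilde n'(r)=O(r^4)$. For each $j$, direct
calculation gives
\[
L\cM_b(w,\dots,w)=\cM_b(w,\dots,Lw,\dots,w)
+\cM_{i\partial_jb-tb\,\partial_j\Phi}(w,\dots,w),
\]
with $Lw$ in the $j$th place. Apply this to $b=iX_j$ and sum over $j$. The terms
containing $t$ add up to $-t\cM_{ia\Phi}$. We cancel them by introducing
\[
\Lambda=Lw+t\sum_{q,\sigma}c_{q,\sigma}\cM_a(w,\dots,w).
\]
This sequence is real, and $\norm{\Lambda-Lw}_2\lesssim\eps^3t^{1/6}$ by
\eqref{eq:prod1}. It satisfies
\begin{multline*}
(\partial_t-D)\Lambda=LD(\chi\,\tilde n(w))+\sum_{q,\sigma}c_{q,\sigma}
\Big(\sum_j\cM_{iX_j}(w,\dots,Lw,\dots,w)\\
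+\cM_{a-\operatorname{div}X}(w,\dots,w)
+t\sum_j\cM_a(w,\dots,D(\chi\,n(w)),\dots,w)\Big).
\end{multline*}

Call a term \emph{negligible} if it is $O(\eps^3t^{-5/6})$ in $\ell^2$. By
\eqref{eq:prod1}, this is true of the terms $\cM_{a-\operatorname{div}X}$, and of the
terms $\cM_{iX_j}$ with $q=4$. By \eqref{eq:prod1} and \eqref{eq:prod2}, it is also
true of any expression of the form $t\,w^4Dw$, in which the factors may be translated
and summed against a rapidly decreasing kernel. Since
\[
|D(\chi\,n(w))(x)|\lesssim\big(|w(x+1)|+|w(x-1)|\big)^2|Dw(x)|,
\]
this covers the last sum. It covers $LD(\chi\,\tilde n(w))$ on $|x|\le3t$ in the same
way. On $|x|>3t$ that term is $O(\eps^5t^{-1})$ in $\ell^2$, because
$|w|\lesssim\eps t^{-1/2}$ there and $\norm{xw}_2\lesssim\eps t$.

In the remaining terms we may replace $Lw$ by $\Lambda$. Indeed, an odd symbol
vanishes on $\{0,\pi\}^q$, so it is a smooth combination of
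$\sin k_1,\dots,\sin k_q$. Applying this to $X_j$, we see that $D$ falls on one of
the three arguments. If that argument is $\Lambda-Lw$, we apply it again to
$\sin k_*$. The error thus has the form $t\,w^4Dw$, possibly with one more factor
$w$. After permuting variables we arrive at
\begin{equation}\label{eq:Lambda}
(\partial_t-D)\Lambda=\sum_\sigma\cM_{iY}(w,w,\Lambda)+\text{negligible terms},
\end{equation}
where $Y=Y_\sigma$ is a real odd symbol on $\T^3$.

In the form $\jb{\cM_{iY}(w,w,\Lambda),\Lambda}$ the last factor has frequency
$-k_*$. Exchanging the two copies of $\Lambda$, we may replace $Y$ by the odd symbol
\[
\tilde Y=\tfrac12\big(Y(k_1,k_2,k_3)+Y(k_1,k_2,-k_*)\big).
\]
Consider $\tilde Y$ on the two circles $k_1=k_2=0$ and $k_1=k_2=\pi$. If $\sigma=0$,
then $k_*=k_3$ there and $\tilde Y$ vanishes. If $\sigma=\pi$, then $\Phi=4\sin k_3$
there, and this divides the odd function $\tilde Y$. In either case there is a smooth
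real even symbol $e$ such that $\tilde Y-e\Phi$ vanishes on both circles. That
difference is then a smooth combination of $\sin k_1$, $\sin k_2$ and
$\cos k_1-\cos k_2$. By \eqref{eq:prod2}, it contributes
$O(\eps^2t^{-1}\norm{\Lambda}_2^2)$ to the form.

The part $e\Phi$ is removed by the modified energy
\[
\mathcal E=\tfrac12\norm{\Lambda}_2^2-\sum_\sigma\jb{\cM_e(w,w,\Lambda),\Lambda}.
\]
When the correction is differentiated, the linear flow produces the symbol $ie\Phi$.
In every other term $\partial_t-D$ falls on one argument. Those terms are
$O(\eps^6t^{-1})$ by \eqref{eq:w}, \eqref{eq:prod1}, \eqref{eq:Lambda} and the bound
$\norm{\Lambda}_2\lesssim\eps t^{1/6}$. Since $D$ is antisymmetric, we conclude that
$|\mathcal E'|\lesssim\eps^4t^{-2/3}$. Also $\mathcal E\sim\norm{\Lambda}_2^2$.
Integration gives $\norm{\Lambda}_2^2\lesssim\eps_0^2+\eps^4t^{1/3}$.
\end{proof}

\begin{lem}\label{lm:ode}
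Assume \eqref{eq:boot1}. Let $0<k<\pi$, $R=T\sin^3k\ge1$ and
$T\le t\le\min(2T,t_*)$. Then
\[
\hat f(k,t)-\hat f(k,T)=\frac{3i\beta}{4\pi}\int_T^t
|\hat f(k,\tau)|^2\hat f(k,\tau)\,\frac{d\tau}\tau
+O\big((\eps_0+\eps^2)R^{-1/12}\big).
\]
\end{lem}

\begin{proof}
Put $s=\sin k$ and $h=(Ts)^{-1/2}=sR^{-1/2}$. Choose
$\varphi\in C_c^\infty((-\frac12,\frac12))$ with integral one, and let
\[
\Gamma(t)=\int\hat f(k+h\xi,t)\varphi(\xi)\,d\xi.
\]
Since $h^{1/2}T^{1/6}=R^{-1/12}$, Lemma~\ref{lm:weight} shows that
$\Gamma(t)-\hat f(k,t)$ is within the allowed error. It is therefore enough to treat
$\Gamma$. Put $\vartheta=kx+2ts$ and $y=h(x+2t\cos k)$. By \eqref{eq:w},
\begin{equation}\label{eq:Gamma}
\Gamma'(t)=2is\sum_x\chi\,n(w)\,e^{-i\vartheta}\Psi(y,t),
\end{equation}
where
\[
\Psi(y,t)=\int\frac{\sin(k+h\xi)}s\,e^{-iy\xi}
e^{-2it(\sin(k+h\xi)-s-h\xi\cos k)}\varphi(\xi)\,d\xi.
\]
Because $Th^2s=1$ and $h\le s$, both $\Psi$ and $T\partial_t\Psi$ are Schwartz
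functions of $y$, with uniform bounds.

We claim that for every $x$,
\begin{equation}\label{eq:packet}
w=2\re(Be^{i\vartheta})+O\big(\eps h\jb{y}^3R^{-1/12}\big),\qquad
B=(4\pi ts)^{-1/2}\Gamma(t)e^{iTy^2/4t-i\pi/4}.
\end{equation}
If $|y|\ge cR^{1/2}$ with $c$ a small constant, this follows from
$|w|\lesssim\eps T^{-1/3}=\eps hR^{1/6}$. Otherwise $x=-2t\cos\kappa$ with
$|\kappa-k|\lesssim h|y|$ and $\sin\kappa=s(1+O(|y|R^{-1/2}))$. Hence
$\hat f(\kappa,t)=\Gamma+O(\eps\jb{y}^{1/2}R^{-1/12})$. The phase $\theta$ in
Proposition~\ref{prop:linear} satisfies $\partial_x\theta=\kappa$ and
$\partial_x^2\theta=(2t\sin\kappa)^{-1}$, so
$\theta=\vartheta+Ty^2/4t+O(|y|^3R^{-1/2})$. That proposition now gives
\eqref{eq:packet}.

It follows that
\[
\chi\,n(w)=\frac{3\beta}2|B|^2w+\beta\re(B^3e^{3i\vartheta})
-\frac\beta2(-1)^x\big(2\re(Be^{i\vartheta})\big)^3
+O\big(\eps^3h^3\jb{y}^{12}R^{-1/12}\big).
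\]
Insert this in \eqref{eq:Gamma}. The values of $y$ have spacing $h$, and
$sh^2=T^{-1}$. So each term contributes $O(\eps^3T^{-1})$, and the remainder
contributes $O(\eps^3T^{-1}R^{-1/12})$. The quantity $|B|^2=|\Gamma|^2/(4\pi ts)$ is
independent of $x$, and
\[
\sum_xwe^{-i\vartheta}\Psi=\int\hat f(k+h\xi,t)\frac{\sin(k+h\xi)}s\varphi(\xi)\,d\xi
=\Gamma+O(\eps R^{-1/2}).
\]
Up to an allowed error, the first term therefore contributes
$\frac{3i\beta}{4\pi t}|\Gamma|^2\Gamma$.

The other terms oscillate. One of them is a multiple of $(-1)^x|B|^2B\Psi$, and
summation by parts gains a factor $h\le R^{-1/2}$. Each of the rest contains
$e^{il\vartheta}$ with $l\in\{2,-2,-4\}$. For these we integrate by parts in $t$ with
$x$ fixed. We have $\partial_t\vartheta=2s$, $|\partial_ty|\le2h$,
$|\Gamma'|\lesssim\eps^3T^{-1}$ and $T^{-1}\le h$. Their time integrals are
consequently $O(\eps^3h/s)=O(\eps^3R^{-1/2})$.
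\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:chain}]
By \eqref{eq:w}, the values of $\hat f$ at $k=0$ and $k=\pi$ are conserved. As long as
$t\sin^3k\le1$, Lemma~\ref{lm:weight} and the Cauchy-Schwarz inequality therefore give
$|\hat f(k,t)|\lesssim\eps_0+\eps^2$. For later times put
\[
\Omega(t)=\frac{3\beta}{4\pi}\int_1^t|\hat f(k,\tau)|^2\,\frac{d\tau}\tau,\qquad
g(t)=e^{-i\Omega(t)}\hat f(k,t).
\]
On $[T,2T]$, the derivative of $g$ is $e^{-i\Omega}$ times the derivative of the error
in Lemma~\ref{lm:ode}. An integration by parts gives
$|g(t)-g(T)|\lesssim(\eps_0+\eps^2)R^{-1/12}$. This is summable over
$T=2^j\sin^{-3}k$, $j\ge0$. Negative $k$ are covered by conjugation, so
$\norm{\hat f}_{L^\infty}\lesssim\eps_0+\eps^2$. Together with Lemma~\ref{lm:weight},
this closes the continuity argument. Thus \eqref{eq:boot1} holds for all $t\ge1$ with
$\eps\sim\eps_0$, and \eqref{eq:decay} follows.

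The same sum shows that $g$ has a limit $g_\infty$. Then
$\Omega(t)-\frac{3\beta}{4\pi}|g_\infty|^2\log t$ has a limit $\Omega_\infty$, and both
converge at the rate $\eps_0(t\sin^3k)^{-1/12}$. The function
$W=g_\infty e^{i\Omega_\infty}$ is continuous, and Proposition~\ref{prop:linear}
gives \eqref{eq:modified}. Finally $\frac12\norm{w(t)}_2^2\to E$, and Plancherel's
theorem yields $\int_0^\pi|W|^2\,dk=2\pi E$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:front}}
By reflection it is enough to treat $x\le0$. For large $\la$, define
$U_\la(X,\tau)=\la w(x,\la^3\tau)$ at the points $X=(x+2\la^3\tau)/\la$, and
interpolate linearly in $X$. Let $y=-X\tau^{-1/3}$. On any compact subset of
$\R\times(0,\infty)$, Proposition~\ref{prop:linear} gives for all large $\la$
\begin{equation}\label{eq:U}
|U_\la|\le C\eps_0\tau^{-1/3}\jb{y}^{-1/4},\qquad
|\partial_XU_\la|\le C\eps_0\tau^{-2/3}\jb{y}^{1/4},
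\end{equation}
with $C$ independent of the compact set. For $\psi\in C_c^\infty(\R)$, equation
\eqref{eq:w} and Taylor's formula give
\[
\frac d{d\tau}\sum_xw\,\psi(X)
=-\frac13\sum_xw\,\psi'''(X)-2\la^2\sum_{x\text{ odd}}n(w)\,\psi'(X)+o(1).
\]
The right side is locally bounded in $\tau$. Together with \eqref{eq:U} and the
Arzel\`a-Ascoli theorem, this shows that every sequence $\la\to\infty$ has a
subsequence along which $U_\la$ converges locally uniformly. The limit $U$ obeys
\eqref{eq:U} everywhere, and it is a distributional solution of
\[
U_\tau=\tfrac13U_{XXX}+\beta(U^3)_X.
\]
We must show that $U(-y,1)=Q_{m_-}(y)$.

Since $L=(x+2t)+t(A-2)$, the bound on $Lw$ passes to the weak limit as
$\norm{XU+\tau U_{XX}}_{L^2}\lesssim\eps_0\tau^{1/6}$. By \eqref{eq:U}, the same bound
holds for
\[
Z=XU+\tau U_{XX}+3\beta\tau U^3.
\]
Now $U\in H^2_{\rm loc}$ and $U_\tau\in H^{-1}_{\rm loc}$, locally uniformly in
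$\tau$, so the chain rule applies to $U^3$. It gives
\[
Z_\tau-\tfrac13Z_{XXX}=3\beta U^2(U+XU_X+3\tau U_\tau)=3\beta U^2Z_X.
\]
The coefficient $U^2$ has Lipschitz constant $O(\eps_0^2/\tau)$. Mollifying in $X$ and
using the Friedrichs commutator lemma, we obtain for $0<\tau<1$
\[
\norm{Z(1)}_{L^2}\le\tau^{-C\eps_0^2}\norm{Z(\tau)}_{L^2}
\lesssim\tau^{1/6-C\eps_0^2}.
\]
Letting $\tau\to0$ shows that $Z(1)=0$. In other words $Q(y)=U(-y,1)$ solves
\eqref{eq:PII}. By \eqref{eq:U} it is small and tends to zero at infinity, so $Q=Q_m$
for some small $m$.

To identify $m$, take an even $\psi\in C_c^\infty(\R)$ with $\psi(0)=1$, and let
$S\ge1$. With $t=\la^3$ and $k=\xi/(\la S)$, Fourier inversion on $\R$ gives
\[
\sum_xw(x,t)\psi(X/S)=\frac1{2\pi}\int_\R
\hat f(k,t)e^{2it(\sin k-k)}\hat\psi(\xi)\,d\xi=\hat f(0,t)+O(\eps_0S^{-1/2}).
\]
Since $\hat f(0,t)=m_-$, letting $\la\to\infty$ and then $S\to\infty$ gives $m=m_-$.
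The limit is thus independent of the subsequence, which proves the theorem for
bounded $y$. For large $|y|$, both $t^{1/3}w$ and $Q_{m_-}$ are
$O(|y|^{-1/4}+t^{-1/6})$. \qed

\subsection{Proof of Corollary \ref{cor:class}}
Stability follows from Theorems~\ref{thm:high} and~\ref{thm:chain}, since
$\jb{x}^{-d}\ell^2\subset\ell^{8/7}$. Suppose that $d=1$, $V''(0)=1$ and
$V'''(0)\ne0$. By \cite[Theorem 1.1]{FP}, for small $h>0$ there is a solitary wave
$\nabla u(x,t)=r(x-ct)$ with $c=1+h^2/24$, and $h^{-2}r(\cdot/h)$ converges in
$H^1(\R)$ to a nonzero limit as $h\to0$. Such a wave does not decay. We check that it
is small in the weighted norm.

The profile solves $c^2r=\Pi*V'(r)$, where $\Pi(x)=(1-|x|)_+$. Hence $r=J*n(r)$, with
$n(r)=V'(r)-r=O(r^2)$ and $J=\sum_{l\ge1}c^{-2l}\Pi^{*l}$. This kernel satisfies
$\norm{J}_{L^1}\lesssim h^{-2}$ and $\norm{xJ}_{L^1}\lesssim h^{-3}$. For
$\phi(x)=\min(|x|,S)$ we get
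\[
\norm{\phi r}_{L^2}\lesssim h^{-3}\norm{r^2}_{L^2}+h^{-2}\norm{\phi r^2}_{L^2}.
\]
If $B$ is a large constant, then $h^{-2}|r|$ is small on $|x|\ge B/h$, and that part
of the last term is absorbed on the left. What remains is $O(h^{1/2})$, uniformly in
$S$. So $\norm{\jb{x}r}_{L^2}\lesssim h^{1/2}$. The velocity profile
$-c^{-1}\int_{x-1}^xV'(r)$ obeys the same bound. Averaging over $t\in[0,1/c]$, we find
a time at which $\norm{\jb{x}(\nabla u,u_t)}_2\lesssim h^{1/2}$. \qed

\section{Properties of the phase function}\label{sec:phase}

\subsection{Proof of Proposition \ref{prop:three}}
The map $k\mapsto(\sqrt{\la_j}\,e^{ik\cdot e_j})_{j=1}^d$ sends $\T^d$ into a sphere of
radius $\varrho=(\sum\la_j)^{1/2}$ in $\mathbb C^d$. The distance between the images of
$k$ and $k'$ is $\gamma(k-k')$. We may assume that no $k_i$ is zero. The numbers
$\gamma(k_i)$ are then the sides $a\le b\le c$ of a triangle with vertices on this
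sphere, and its circumradius is at most $\varrho$. By Heron's formula,
\[
(a+b+c)(b+c-a)(a+c-b)(a+b-c)\ge(abc/\varrho)^2.
\]
The first three factors are at most $3c$, $2c$ and $2a$, and $b\ge c/2$. Hence
$a+b-c\ge ac^2/(48\varrho^2)$. Every other choice of signs gives at least as large a
modulus. \qed

\subsection{Proof of Proposition \ref{prop:disp}}
Let $\eta_N$ be a smooth cutoff to a slight enlargement of block $N$. By interpolation
with $\ell^2$, it suffices to show that
\begin{equation}\label{eq:kernel}
\Big|\int e^{i(k\cdot x-t\gamma(k))}\eta_N(k)\,dk\Big|\lesssim\Theta_N(t)^2.
\end{equation}

First let $N<1$. If $N|t|\le1$ the trivial bound $CN^d$ is enough. If $|x|\ll|t|$ the
phase is nonstationary and the integral is $O(N^d(N|t|)^{-1})$, which is also enough.
Assume then that $|x|\gtrsim|t|\ge1/N$. The level set $\gamma=s$ is the dilate by $s$
of the surface
\[
\sum_j\la_j\big(\xi_j^2-\tfrac1{12}s^2\xi_j^4+\cdots\big)=1.
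\]
For small $s$ these surfaces have positive curvature, depend smoothly on $s^2$, and
move strictly outward as $s^2$ grows. Their support function $p(s^2,x)$ therefore
satisfies $\partial p/\partial(s^2)\sim|x|$. If $c_0$ is small, it follows that
$\partial_s^2(sp)\sim N|x|$ for $s\sim N$. Stationary phase on the level sets reduces
the integral to
\[
\sum_\pm\int_{s\sim N}e^{i(\pm sp(s^2,x)-ts)}b_\pm(s,x)\,ds,\qquad
|b_\pm|+N|\partial_sb_\pm|\lesssim N(N|x|)^{-1/2}.
\]
By the trivial bound and van der Corput's lemma, this is at most a constant times
$N(N|x|)^{-1/2}\min(N,(N|x|)^{-1/2})$, as required.

Now let $N=1$. Freezing $k_3,\dots,k_d$ reduces the problem to $d=2$, with
$\omega\ge0$ in a bounded interval and with the amplitude supported where
$\gamma\gtrsim1$. We claim that every critical point of $k\cdot v-\gamma(k)$ has type
$A_1$, $A_2$ or $A_3$. Given this, stationary phase in one variable and van der
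Corput's lemma in the other give the bound $C|t|^{-1/2-1/4}$, locally uniformly in $v$
and $\omega$. Large $v$ are nonstationary, so \eqref{eq:kernel} follows by compactness.

The claim is proved in \cite{BG} for $\omega>0$, and in \cite{Schultz} for $\omega=0$
and $\la_1=\la_2$. Here is a short argument that covers all parameters. Put
$c_j=\cos k_j$. The Hessian determinant of $\gamma$ is a nonzero multiple of
$c_1c_2\gamma^2-\la_1c_2(1-c_1^2)-\la_2c_1(1-c_2^2)$. The critical point is thus
nondegenerate if exactly one $c_j$ vanishes.

Suppose that $c_1c_2\ne0$. The phase is the value of
$k\cdot v-\frac s2\gamma^2-\frac1{2s}$ at its nondegenerate critical point in $s>0$.
The type is unchanged if we eliminate $k$ instead, by solving $s\la_j\sin k_j=v_j$.
This leaves a function of $s$ whose derivative is
\[
g(y)=\frac y2+\sum_j\la_jc_j-\text{const},\qquad
y=s^{-2},\quad(\la_jc_j)^2=\la_j^2-v_j^2y.
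\]
Put $a_j=v_j^2/(\la_jc_j)$ and $b_j=v_j^2/(\la_jc_j)^2$. If $g'=g''=g'''=0$, then
\[
a_1+a_2=1,\qquad a_1b_1+a_2b_2=0,\qquad a_1b_1^2+a_2b_2^2=0.
\]
The first two equations imply that neither $v_j$ is zero. The last two then give
$b_1=b_2$ and $a_1+a_2=0$, a contradiction. So the type is at most $A_3$.

Finally suppose that $c_1=c_2=0$. By symmetry we may write $k_j=\frac\pi2+\xi_j$. Let
$\gamma_0$ be the value of $\gamma$ at $\xi=0$, and put
$\zeta=\la_1\xi_1+\la_2\xi_2$. As in \cite{CI}, the phase minus its critical value is a
nonvanishing multiple of
\[
\gamma^2-(\gamma_0+\zeta/\gamma_0)^2
=-\zeta^2/\gamma_0^2-\tfrac13(\la_1\xi_1^3+\la_2\xi_2^3)+O(|\xi|^5).
\]
If $\la_1\ne\la_2$, the cubic term does not vanish on $\zeta=0$ and the type is $A_2$.
If $\la_1=\la_2$, that term equals $-\frac13\zeta(\xi_1^2-\xi_1\xi_2+\xi_2^2)$, and
completing the square shows that the type is $A_3$. \qed

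\subsection{Proof of Proposition \ref{prop:linear}}
This is a lattice version of the Airy estimates in \cite{HN} and \cite{GPR}. By
reflection we may assume $x\le0$. Since $w$ is real, it suffices to study
\[
\frac1\pi\re\int_0^\pi e^{i\phi(k)}b(k)\hat f(k)\,dk,\qquad
\phi=kx+2t\sin k,\quad b=(e^{ik}-1)^l,\quad l=0,1.
\]
The bound for $Dw$ follows from the case $l=1$. Let $\kappa\in[0,\frac\pi2]$ be the
stationary point, or let $\kappa=0$ if $x<-2t$. Put $h=(t\rho)^{-1/2}\le\rho$. The
interval $|k-\kappa|\le h$ contributes $O(\eps\rho^lh)$. On the rest of $[0,\pi]$ we
have $|\phi'|\gtrsim t|k-\kappa|(\rho+k)$ and $|\phi''|\lesssim tk$. Hence
\[
|b/\phi'|\lesssim\rho^lh^2|k-\kappa|^{-1},\qquad
|(b/\phi')'|\lesssim\rho^lh^2|k-\kappa|^{-2}.
\]
Integrate by parts there. By the Cauchy-Schwarz inequality, the term containing
$\partial_k\hat f$ is at most a constant times
$\eps t^{1/6}\rho^lh^{3/2}=\eps\rho^lh(t\rho^3)^{-1/12}$. All other terms are
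$O(\eps\rho^lh)$. This proves the upper bounds.

The asymptotic formula follows from them if $t\sin^3\kappa\le1$. Otherwise
$\rho\sim\sin\kappa$. Repeat the argument with $l=0$ and with $\hat f$ replaced by
$\hat f-\hat f(\kappa)$, which is $O(\eps t^{1/6}|k-\kappa|^{1/2})$. Every term is then
$O(\eps h(t\rho^3)^{-1/12})$. It remains to note that stationary phase in the variable
$k/\kappa$ gives
\[
\int_0^\pi e^{i\phi}\,dk=\Big(\frac\pi{t\sin\kappa}\Big)^{1/2}e^{i\theta-i\pi/4}
+O\big(h(t\rho^3)^{-1/2}\big).
\]
This completes the proof. \qed

\subsection{Proof of Proposition \ref{prop:division}}
Let $\cI$ be the ideal of smooth functions generated by
$\partial_j\Phi-\partial_1\Phi=2(\cos k_j-\cos k_1)$, $j\ge2$. We claim that
\begin{equation}\label{eq:ideal}
2\sin k_*\,\partial_1\Phi=a\Phi+\sum_{j\ge2}b_j(\partial_j\Phi-\partial_1\Phi)
\end{equation}
for some smooth real functions $a$ and $b_j$. Given this, take $X_j=-b_j$ for $j\ge2$
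and $X_1=2\sin k_*+\sum b_j$. Since $\Phi$ and $\sin k_*$ are odd, we may then replace
each $X_j$ by its odd part and $a$ by its even part.

By a partition of unity, it is enough to prove \eqref{eq:ideal} near each point. There
is nothing to prove unless $\Phi=0$ and all the $\cos k_j$ are equal. At such a point
$k_j=\pm\kappa$. If $l$ is the sum of the signs, then
\[
\tfrac12\Phi=l\sin\kappa-\cos\sigma\,\sin l\kappa.
\]

Suppose first that $\sin\kappa\ne0$. For $|l|\ge2$ we have
$|\sin l\kappa|<|l\sin\kappa|$. So $\Phi=0$ forces either $l=0$, or $|l|=1$ and
$\sigma=0$. Near the point, the generators of $\cI$ have independent differentials and
cut out the curve obtained by varying $\kappa$. Along this curve $\sin k_*$ vanishes if
$l=0$, and $\partial_1\Phi=2(\cos k_1-\cos k_*)$ vanishes in the other case. The left
side of \eqref{eq:ideal} therefore belongs to $\cI$ near the point.

Suppose next that $\sin\kappa=0$. Write $k_j=\kappa+\xi_j$ and $\Xi=\sum\xi_j$, and
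introduce the signs $\iota=\cos\kappa$ and $\iota'=\cos(q\kappa+\sigma)$. Define entire
functions $\mathcal S$ and $\mathcal C$ by $\sin\xi=\xi\mathcal S(\xi^2)$ and
$\cos\xi=\mathcal C(\xi^2)$. Near $\xi=0$ the ideal $\cI$ is generated by the functions
$\xi_j^2-\xi_1^2$. Hence $\sum\sin\xi_j\equiv\Xi\,\mathcal S(\xi_1^2)$ modulo $\cI$,
and
\begin{align*}
\Phi&\equiv2\Xi\big(\iota\mathcal S(\xi_1^2)-\iota'\mathcal S(\Xi^2)\big)
\pmod{\cI},\\
2\sin k_*\,\partial_1\Phi&=4\iota'\,\Xi\,\mathcal S(\Xi^2)
\big(\iota\mathcal C(\xi_1^2)-\iota'\mathcal C(\Xi^2)\big).
\end{align*}
It remains to see that the quotient
\[
\frac{\iota\mathcal C(y)-\iota'\mathcal C(y')}{\iota\mathcal S(y)-\iota'\mathcal S(y')}
\]
is smooth near $y=y'=0$. If $\iota\ne\iota'$, the denominator does not vanish there. If
$\iota=\iota'$, both parts are divisible by $y-y'$, and after this division the
denominator equals $\iota\mathcal S'(0)=-\iota/6$ at the origin. This proves
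\eqref{eq:ideal}. \qed

\end{document}
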